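\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\ff}{\mathbf f}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem*{conj}{Kobayashi Hyperbolicity Conjecture in Dimension Two}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolicity of Almost Every Surface of Degree at Least Five]
{Deformations of Brody Discs and the Optimal Hyperbolicity Degree Bound for Almost Every Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Kobayashi hyperbolicity, quintic surfaces, Brody curves, jet differentials, holomorphic motions}

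\begin{abstract}
We determine the degrees in which almost every surface in $\PP^3$ is Kobayashi hyperbolic. For every $d\geqslant5$ we prove:
\begin{itemize}
\item The surfaces of degree $d$ that are singular or nonhyperbolic form a closed set of real Hausdorff codimension at least $2$.
\item Among the forms of degree $d$ with integer coefficients, those defining a smooth hyperbolic surface have density one.
\end{itemize}
In particular, hyperbolic quintic surfaces exist. The degree $5$ is optimal. The earlier bounds $17$ (Hou--Huynh--Merker--Xie) and $15$ (Cui--Hou--Liu--Xie) concern genericity in the algebraic sense. Ours concerns genericity in measure, for which Guo--Hou--Xie obtained the sharp bound in large dimension.

The proof uses one jet differential of arbitrary order. It places all large Brody discs very close to algebraic curves in families of polynomially bounded degree, and holomorphic motions then deform these curves with the surface.
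\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Motivation}
A compact complex manifold is \emph{Kobayashi hyperbolic} when its intrinsic pseudo-distance separates points. Brody~\cite{Brody} showed that a projective manifold fails to be hyperbolic exactly when it carries a \emph{Brody curve}, that is, a nonconstant holomorphic map from $\C$ with bounded Fubini--Study derivative. He also showed that, in a smooth family, hyperbolicity is open for the Euclidean topology.

\begin{conj}
A general surface of degree $d\geqslant5$ in $\PP^3$ is hyperbolic.
\end{conj}

Here \emph{general} refers to a nonempty Zariski-open set of equations, \emph{very general} to a countable intersection of such sets, and \emph{almost every} to Lebesgue measure. The degree $5$ cannot be lowered, since every smooth surface of degree at most $4$ contains a rational curve (see~\cite{MM} for quartics).

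Clemens~\cite{Clemens} and Xu~\cite{Xu} excluded rational and elliptic curves from very general surfaces of degree $d\geqslant5$. Coskun--Riedl~\cite{CR} proved that the very general quintic is algebraically hyperbolic. Transcendental curves have required much larger degrees. Hyperbolicity of very general surfaces was proved by McQuillan~\cite{McQ} for $d\geqslant36$, by Demailly--El Goul~\cite{DEG} for $d\geqslant21$, by P\u aun~\cite{Paun} for $d\geqslant18$, and by Hou--Huynh--Merker--Xie~\cite{HHMX} for $d\geqslant17$. Xie--Zhao~\cite{XZ} passed from very general to general surfaces. Cui--Hou--Liu--Xie~\cite{CHLX} reached $d\geqslant15$, which is the limit of the Riemann--Roch count of invariant $2$-jet differentials. As far as we know, the lowest degree of any previously known hyperbolic surface in $\PP^3$ is that of Duval's sextic~\cite{Duval}; see~\cite[\S1.5]{GHX}.

Recently Guo--Hou--Xie~\cite{GHX} proved that almost every hypersurface of degree $d\geqslant2n-2$ in $\PP^n$ is hyperbolic when $n$ is large. According to~\cite[\S1.7]{GHX}, a companion paper, which we have not seen, extends this to $n\geqslant13$ and settles the almost-everywhere statement for complements of plane curves of degree at least $5$, while compact cases remain open for $3\leqslant n\leqslant12$. The present paper settles the compact case $n=3$.

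\subsection{Differential Equations for Entire Curves}
We need only the following classical facts about the bundles $E^{GG}_{k,m}T_X^*$ of jet differentials of order $k$ and weighted degree $m$.

\begin{thm}\label{thm:GG}
Let $X\subset\PP^3$ be a smooth surface of degree $d\geqslant5$.
\begin{enumerate}
\item For suitable $k,m\geqslant1$, the bundle $E^{GG}_{k,m}T_X^*\otimes\mathcal O_X(-1)$ has a nonzero global section $\omega$ \textup{(\cite{GG}; see also \cite{Dem11})}.
\item Any such section vanishes on the $k$-jets of every holomorphic map $\C\to X$ \textup{(\cite{GG,SY,Dem97})}.
\end{enumerate}
\end{thm}

The arguments of~\cite{DEG,Paun,HHMX,CHLX} take $k=2$ and produce a second, independent equation. We shall need neither a second equation nor a bound on $k$.

\subsection{The Strategy of Guo--Hou--Xie}
Suppose that a curve $\ff$ on the cone $\{F=0\}$ followed every deformation $F+\sigma G$ of the equation. Its velocity $A_G$ would satisfy
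\begin{equation}\label{eq:variation}
dF_{\ff}(A_G)+G(\ff)=0.
\end{equation}
Determinants formed from $\ff$, $\ff'$ and the $A_G$ would then lead to a contradiction, by the variational method of Clemens, Ein and Voisin~\cite{Clemens,Ein,Voisin}. However, entire curves are not known to deform.

The idea of~\cite{GHX} is to construct approximate velocities on large discs, for almost every $F$, by a volume estimate on a variety of polynomial approximants. For discs of characteristic $H$, the degree bound for this variety is exponential in $H$. The velocities therefore carry an exponential loss, which has to be absorbed by the large number of coefficients of $F$. We follow this general plan, but construct the velocities differently, with a loss of only $e^{\sqrt H}$.

\subsection{Main Results}
The construction rests on two lemmas. In both, the point is that the degrees grow polynomially.

\begin{lem}[Key Approximation Lemma]\label{lem:approx}
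Let $\partial$ be a $\C$-linear derivation of $\C[z]=\C[z_1,\dots,z_m]$, with $m\geqslant2$. There is a constant $C$ such that for each $D\geqslant1$ there is a set $\mathcal C_D\subset\C[z,x_1,x_2]$ with the following properties.
\begin{enumerate}
\item It has at most $CD^4$ elements, each of total degree at most $CD^4$ and of degree at most $D$ in $(x_1,x_2)$.
\item For every $\zeta\in\C^m$ there is $P\in\mathcal C_D$ such that $P_\zeta:=P(\zeta,\cdot,\cdot)$ is nonzero and $\partial^j\bigl(P_\zeta(z_1,z_2)\bigr)$ vanishes at $z=\zeta$ for all $0\leqslant j<D^2/2$.
\end{enumerate}
\end{lem}

Let $\DD$ be the unit disc. We call a set of polynomials \emph{stable} along a holomorphic map if the pullback of each member vanishes either identically or nowhere.

\begin{lem}[Key Motion Lemma]\label{lem:motion}
Let $\mathcal P$ be a set of at most $L$ polynomials of degree at most $L$ in $(b,z,x)\in\C^N\times\C^m\times\C^3$, where $L\geqslant2$. There is a nonzero $\Theta\in\C[b]$, of degree at most $L^{2\cdot7^{m+3}}$, with the following property.

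Given a holomorphic map $b\colon\DD\to\{\Theta\neq0\}$ and a point $\zeta\in\C^m$, there is a holomorphic map $z\colon\DD\to\C^m$ with $z(0)=\zeta$ such that every point of $\C^3$ is the value at $0$ of a holomorphic map $\xi\colon\DD\to\C^3$ for which $\mathcal P$ is stable along $(b,z,\xi)$.
\end{lem}

Let $V=\C[X_0,X_1,X_2,X_3]_d$ and $N=\dim V$. Let $V_{\mathbb R}$ be the space of real forms, and put $X_F=\{F=0\}\subset\PP^3$. Denote by $\mathcal B_d\subset V$ the set of forms that do not define a smooth Kobayashi hyperbolic surface.

\begin{thm}\label{thm:main}
For every $d\geqslant5$, the set $\mathcal B_d$ is closed and has Hausdorff dimension at most $2N-2$. Moreover, $\mathcal B_d\cap V_{\mathbb R}$ has Lebesgue measure zero in $V_{\mathbb R}$.

In particular, the smooth hyperbolic surfaces of degree $d$ form an open dense set of full measure.
\end{thm}

\begin{cor}\label{cor:integer}
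Let $d\geqslant5$. Among the forms of degree $d$ with integer coefficients in $[-B,B]$, the proportion defining a smooth hyperbolic surface tends to $1$ as $B\to\infty$. In particular, there are smooth hyperbolic quintic surfaces defined over $\mathbb Q$.
\end{cor}

Theorem~\ref{thm:main} covers the whole conjectured range of degrees, but it falls short of the conjecture: we do not prove that $\mathcal B_d$ lies in a proper algebraic subset, or even in countably many. For $d\geqslant15$ this stronger statement is known~\cite{HHMX,XZ,CHLX}, so our contribution lies in the range $5\leqslant d\leqslant14$.

\subsection{Overview of the Approach}
Take a disc of large characteristic $H$ in a Brody curve on $X_F$. The proof has three steps.

\begin{itemize}
\item \textbf{Approximation.} By Theorem~\ref{thm:GG}, a plane projection of the curve solves an algebraic differential equation, and so is determined by finitely many numbers $\zeta$. Lemma~\ref{lem:approx} gives a plane curve of degree at most $H^6$ which follows the projected disc very closely. This is a version of the auxiliary polynomials of transcendence theory and of the extactic construction~\cite{Pereira}.

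\item \textbf{Motion.} Lemma~\ref{lem:motion} gives a hypersurface in $V$ of degree polynomial in $H$. Almost every $F$ lies at distance at least $e^{-\sqrt H}$ from it for all large $H$. The approximating curve then moves with the surface, and Schottky's theorem bounds its speed. The lemma combines the projection operator of Collins~\cite{Collins} with S\l odkowski's theorem~\cite{Slod}. It is close in spirit to the trivialization of Zariski equisingular families~\cite{PP}.

\item \textbf{Variation.} From the velocities we build a nearly holomorphic differential with negative twist on the disc, and Jensen's formula gives $H=O(\sqrt H)$. To include $d=5$, we use an explicit form of the scroll argument of Coskun--Riedl~\cite{CR}.
\end{itemize}

\subsection{Structure of the Paper}
Section~\ref{sect:prelim} collects the background. The two key lemmas are proved in Sections~\ref{sect:approx} and~\ref{sect:motion}, and applied to Brody discs in Section~\ref{sect:discs}. Section~\ref{sect:main} proves the main results, and Section~\ref{sect:further} states what remains open.

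\section{\bf Preliminaries}\label{sect:prelim}

We fix $d\geqslant5$. Write $x_j=X_j/X_0$ for the affine coordinates and $F_j=\partial F/\partial X_j$. We give $V$ the Hermitian norm for which the monomials are orthonormal.

\subsection{Polynomial Differential Systems}
Let $X_F$ be smooth. We call an entire curve $f\colon\C\to X_F$ \emph{adapted} if $X_0F_3$ does not vanish identically on $f$ and $x_1\circ f$ is nonconstant. For a given nonconstant $f$, these conditions hold on a nonempty Zariski-open set of linear coordinate systems. Hence $f$ becomes adapted after a change of coordinates in $\mathrm{GL}_4(\mathbb Q)$. We also write $x_j$ for $x_j\circ f$.

\begin{lem}\label{lem:ode}
There is a countable set $\mathscr D$ of derivations of polynomial rings $\C[z_1,\dots,z_m]$, with varying $m$, having the following property. For every smooth $X_F$ and every adapted entire curve in $X_F$, there are $\partial\in\mathscr D$ and meromorphic functions $z_1=x_1,\ z_2=x_2,\ z_3,\dots,z_m$ on $\C$ such that
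\[
\frac{d}{dx_1}\,g(z)=(\partial g)(z)\qquad\text{for every polynomial }g.
\]
\end{lem}

\begin{proof}
Put $y_j=d^jx_2/dx_1^j$. We first show that $x_1,y_0,\dots,y_k$ are algebraically dependent over $\C$ for some $k$. We may assume that $x_1$ and $x_2$ are algebraically independent. Then $f$ is Zariski dense, and $f^*\C(X_F)$ is algebraic over $\C(x_1,x_2)$.

Take $\omega$ as in Theorem~\ref{thm:GG}. On $\{X_0F_3\neq0\}$ the functions $x_1,x_2$ are local coordinates. On the jets with $x_1'\neq0$ we may use $x_1',\dots,x_1^{(k)},y_1,\dots,y_k$ as fibre coordinates. In these, $\omega$ is a nonzero polynomial in $x_1',\dots,x_1^{(k)}$ with coefficients in $\C(X_F)[y_1,\dots,y_k]$. It vanishes on $f\circ\phi$ for every polynomial $\phi$. At a general point of $f$, such reparametrizations leave the $y_j$ unchanged and give arbitrary values to $x_1'\neq0,x_1'',\dots,x_1^{(k)}$. So every coefficient of $\omega$ vanishes along $f$, and the dependence follows.

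Choose a nonzero relation $\Phi(x_1,y_0,\dots,y_k)=0$ of least total degree. It involves some $y_j$ because $x_1$ is nonconstant, and we let $k$ be the largest index that occurs. By minimality, $S=\partial\Phi/\partial y_k$ does not vanish identically along $f$. Let $z$ consist of $x_1,y_0,\dots,y_k$, of $u=1/S$, and of the coefficients of $\Phi$. Let $\partial$ kill these coefficients, and put
\begin{gather*}
\partial x_1=1,\qquad \partial y_j=y_{j+1}\quad(j<k),\\
\partial y_k=-u\Bigl(\Phi_{x_1}+\sum_{j<k}y_{j+1}\Phi_{y_j}\Bigr),\qquad
\partial u=-u^2\,\partial S.
\end{gather*}
This derivation has the required property. Since the coefficients of $\Phi$ are among the variables, it depends only on $k$ and $\deg\Phi$.
\end{proof}

\subsection{Function Theory in One Variable}
We use Schottky's theorem in the following form~\cite{Ahlfors}. If $g$ is holomorphic on a disc and omits $0$ and $1$, and if $K$ is a compact subset, then
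\begin{equation}\label{eq:schottky}
\max_K\log^+|g|\leqslant C_K\Bigl(1+\min_K\log^+|g|\Bigr),
\end{equation}
where $C_K$ depends only on the hyperbolic diameter of $K$. The estimate also holds for the constants $0$ and $1$.

\begin{thm}[S\l odkowski~\cite{Slod}]\label{thm:slod}
Let $E\subset\PP^1$. Suppose that $h\colon\DD\times E\to\PP^1$ is holomorphic in the first variable, injective in the second, and satisfies $h(0,\cdot)=\mathrm{id}$. Then $h$ extends to $\DD\times\PP^1$ with the same three properties.
\end{thm}

\begin{lem}\label{lem:minmod}
Let $\phi$ be holomorphic on $\{|t|<16\}$, and let $L\geqslant1$. Suppose that $|\phi|\leqslant e^L$ and $\max_{|t|\leqslant1}|\phi|\geqslant e^{-L}$. Then $\phi$ has at most $CL$ zeros in $\{|t|<8\}$. If $0<\rho\leqslant1/2$, then $|\phi(t)|\geqslant\rho^{CL}$ at every point $|t|\leqslant4$ at distance at least $\rho$ from these zeros. The constant $C$ is absolute.
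\end{lem}

\begin{proof}
Jensen's formula, centred at a point $|t|\leqslant1$ where $|\phi|\geqslant e^{-L}$, bounds the number of zeros. Let $B$ be the Blaschke product of the disc $\{|t|<8\}$ with these zeros. The function $L-\log|\phi/B|$ is nonnegative and harmonic there, and is at most $2L$ at the chosen point. By Harnack's inequality it is at most $CL$ for $|t|\leqslant4$. At the points in the statement, each factor of $B$ has modulus at least $\rho/16$.
\end{proof}

\section{\bf Proof of Key Approximation Lemma~\ref{lem:approx}}\label{sect:approx}

Put $K=\binom{D+2}{2}-1\geqslant D^2/2$. Let $M(z)$ be the square matrix of size $K+1$ defined as follows. Its columns are indexed by the pairs $(a,b)$ with $a+b\leqslant D$. For $0\leqslant j<K$, its $j$-th row has the entries $\partial^j(z_1^az_2^b)$. Its last row is zero. Each application of $\partial$ raises degrees by a bounded amount, so the entries have degree $O(D^2)$.

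Expand the adjugate matrix as
\[
\adj\bigl(M(z)+\varepsilon I\bigr)=\sum_{i=0}^KB_i(z)\,\varepsilon^i,\qquad B_K=I.
\]
To each column $(p_{ab}(z))$ of each $B_i$, associate the polynomial $\sum p_{ab}(z)x_1^ax_2^b$. These polynomials form $\mathcal C_D$. There are at most $(K+1)^2$ of them, and their degrees are $O(D^4)$.

Given $\zeta$, let $i$ be the least index with $B_i(\zeta)\neq0$. Compare the coefficients of $\varepsilon^i$ in
\[
\bigl(M(\zeta)+\varepsilon I\bigr)\adj\bigl(M(\zeta)+\varepsilon I\bigr)=\det\bigl(M(\zeta)+\varepsilon I\bigr)\,I.
\]
This shows that $M(\zeta)B_i(\zeta)$ is a scalar matrix. Its last row is zero, so it vanishes. Any nonzero column of $B_i(\zeta)$ therefore gives the required $P$. \qed

\section{\bf Proof of Key Motion Lemma~\ref{lem:motion}}\label{sect:motion}

\subsection{Elimination of One Variable}
Let $\mathcal P\subset\C[u,w]$ be finite, where $w$ is a single variable and $u$ a tuple of variables. For $q=\sum_i q_i(u)w^i$, write $q^{[s]}=\sum_{i\leqslant s}q_i(u)w^i$. Let $\Pr_w\mathcal P\subset\C[u]$ consist of:
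\begin{itemize}
\item all coefficients, with respect to $w$, of the members of $\mathcal P$;
\item all principal subresultant coefficients of $q^{[s]}$ and $\partial q^{[s]}/\partial w$, formed with degrees $s$ and $s-1$, where $q=gh$ with $g,h\in\mathcal P$ and $2\leqslant s\leqslant\deg_wq$.
\end{itemize}
The latter are minors of the Sylvester matrix. For a polynomial of exact degree $s$, the index of the first nonzero one is the degree of its greatest common divisor with its derivative~\cite[Chapter~4]{BPR}. Their vanishing pattern thus determines the number of distinct roots.

If $\mathcal P$ has at most $L$ members, of degree at most $L$, then $\Pr_w\mathcal P$ has at most $6L^4$ members, of degree at most $8L^2$. For $L\geqslant2$, both numbers are at most $L^7$.

\begin{lem}\label{lem:roots}
Let $u$ be a holomorphic map from a disc or a bidisc $\Omega$, along which $\Pr_w\mathcal P$ is stable.
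\begin{enumerate}
\item There are holomorphic functions $\eta_i$ on $\Omega$, with pairwise disjoint graphs, such that for each $g\in\mathcal P$ either $g(u,w)\equiv0$ or
\[
g(u,w)=c_g\prod_i(w-\eta_i)^{n_{g,i}},
\]
where $c_g$ is holomorphic and nowhere zero, and the $n_{g,i}\geqslant0$ are integers.
\item If $\Omega=\DD$, then every $w_0\in\C$ is the value at $0$ of a holomorphic function $w$ on $\DD$ such that $\mathcal P$ is stable along $(u,w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since its coefficients are stable, each $g(u,\cdot)$ is either zero throughout $\Omega$ or of constant degree. Let $g$ and $h$ be of the second kind. Then $(gh)(u,\cdot)$ has constant degree and, by stability of the subresultants, a constant number of distinct roots.

By continuity of roots, a multiple root cannot split without increasing this number. The distinct roots are therefore locally continuous functions of constant multiplicity. They are holomorphic, since each is a simple root of a suitable derivative. They are single-valued, since $\Omega$ is simply connected. Taking $h=g$ gives the factorization of $g$. Taking $h$ arbitrary shows that a root of $g$ and a root of $h$ agree everywhere or nowhere. This proves~(1).

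For~(2), apply Theorem~\ref{thm:slod} to the motion that fixes $\infty$ and sends $\eta_i(0)$ to $\eta_i(\sigma)$. The trajectory $w$ of $w_0$ is holomorphic and avoids $\infty$. It either equals one of the $\eta_i$ or is disjoint from all of them. Stability now follows from~(1).
\end{proof}

\subsection{End of the Proof of the Key Motion Lemma~\ref{lem:motion}}
Starting from $\mathcal P$, apply $\Pr$ successively for the variables $x_3,x_2,x_1,z_m,\dots,z_1$. The result is a subset of $\C[b]$ whose cardinality and degrees are at most $L^{7^{m+3}}$. Let $\Theta$ be the product of its nonzero members.

This subset is stable along any disc $b\colon\DD\to\{\Theta\neq0\}$. We apply Lemma~\ref{lem:roots}(2) first $m$ times, to construct $z$ with $z(0)=\zeta$. Keeping $z$ fixed, we apply it three more times to construct $\xi$ with any prescribed initial value. \qed

\section{\bf Applications to Brody Discs}\label{sect:discs}

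For an integer $H\geqslant2$ we put
\begin{equation}\label{eq:scales}
D=H^6,\qquad r=e^{-\sqrt H},\qquad \rho=e^{-H^3}.
\end{equation}

\subsection{The Exceptional Set}
Fix $\partial\in\mathscr D$, and let $\mathcal C_D$ be given by Lemma~\ref{lem:approx}. For $P\in\mathcal C_D$, put
\[
\mathcal Q_P=\Pr\nolimits_{x_2}\{P,\ x_2,\ x_2-1\}\subset\C[z,x_1].
\]
Let $\mathcal P_P$ be the set of polynomials in $(b,z,x)\in V\times\C^m\times\C^3$ consisting of:
\begin{itemize}
\item the universal equation $b(1,x_1,x_2,x_3)$;
\item the polynomials $x_i$, $x_i-1$ and $x_i-x_j$;
\item $P$, the members of $\mathcal Q_P$, and their coefficients with respect to $x_1$.
\end{itemize}
Let $\Theta_P$ be given by Lemma~\ref{lem:motion}, and put
\[
\Sigma_{\partial,H}=\bigcup_{P\in\mathcal C_D}\{\Theta_P=0\}\subset V.
\]
By the two key lemmas, this hypersurface has degree at most $H^\kappa$, where $\kappa$ depends only on $\partial$ and $d$.

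Let $\mathcal E_{\partial,H}$ be the set of $F\in V$ such that, for some monomial $G$, the disc $\{F+r\sigma G:\sigma\in\DD\}$ meets $\Sigma_{\partial,H}$. Let $\mathcal E_\partial$ be the set of $F$ lying in $\mathcal E_{\partial,H}$ for infinitely many $H$. Finally, put $\mathcal E=\bigcup_{\partial\in\mathscr D}\mathcal E_\partial$.

\begin{lem}\label{lem:small}
The set $\mathcal E$ has Hausdorff dimension at most $2N-2$, and $\mathcal E\cap V_{\mathbb R}$ has measure zero in $V_{\mathbb R}$.
\end{lem}

\begin{proof}
It suffices to treat one $\mathcal E_\partial$ inside one bounded set. In a fixed ball, $\Sigma_{\partial,H}$ has $(2N-2)$-dimensional volume $O(H^\kappa)$. By Lelong's inequality, its volume in any ball of radius $r$ centred on it is at least a constant times $r^{2N-2}$. Taking a maximal $2r$-separated subset, we cover the relevant part of $\mathcal E_{\partial,H}$ by $O(H^\kappa r^{2-2N})$ balls of radius $3r$. Since $\sum_HH^\kappa e^{-\varepsilon\sqrt H}<\infty$ for every $\varepsilon>0$, the first assertion follows.

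Fix a monomial $G$. For almost every real line of direction $G$, the complexification meets $\Sigma_{\partial,H}$ in at most $H^\kappa$ points. The points of the real line within distance $r$ of these form a set of length at most $2H^\kappa r$. Fubini's theorem and the Borel--Cantelli lemma give the second assertion.
\end{proof}

\subsection{Choice of the Discs}\label{subsect:discs}
For the rest of this section, let $F\notin\mathcal E$ define a smooth surface, and let $f$ be an adapted Brody curve in $X_F$. Take $\partial$ and $z$ from Lemma~\ref{lem:ode}. After a translation of the source, we may assume that $z$ is holomorphic at $0$ and that $X_0F_3$ and $x_1'$ do not vanish there. Put $\zeta=z(0)$. Constants $C,c>0$ may now depend on $F$, $f$ and $\partial$, but not on the radius $R$ chosen below.

Let $\tilde f\colon\C\to\C^4\setminus\{0\}$ be a holomorphic lift of $f$. The characteristic function
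\[
T(R)=\frac1{2\pi}\int_0^{2\pi}\log\|\tilde f(Re^{i\theta})\|\,d\theta-\log\|\tilde f(0)\|
\]
is increasing. For large $R$ it satisfies $c\log R\leqslant T(R)\leqslant CR^2$, because $f$ is nonconstant with bounded derivative. By the upper bound, there are arbitrarily large $R$ with $T(16R)\leqslant16^3\,T(R)$.

Take such an $R$, sufficiently large, and put $H=\lceil T(R)\rceil$. Then
\[
R\leqslant e^{CH},\qquad F\notin\mathcal E_{\partial,H}.
\]

Let $\varphi$ be holomorphic on $\{|t|<16\}$, with $\operatorname{Re}\varphi$ having the boundary values $\log\|\tilde f(Rt)\|$. Put
\[
\ff(t)=(f_0,f_1,f_2,f_3)=e^{-\varphi(t)}\tilde f(Rt),\qquad
\lambda=\frac{\|\ff\wedge\ff'\|}{\|\ff\|^2}.
\]
From now on, $x_j=f_j/f_0$ is a function of the rescaled variable $t$. We have
\begin{equation}\label{eq:basic}
\|\ff\|\leqslant1,\qquad \log\|\ff(0)\|=-T(16R)\geqslant-CH,\qquad \lambda\leqslant CR.
\end{equation}

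\begin{lem}\label{lem:lower}
For $|t|\leqslant4$ we have $\|\ff(t)\|\geqslant e^{-CH^2}$.
\end{lem}

\begin{proof}
Let $g$ be the Green function of $\{|t|<16\}$, and let $\mu$ be $\lambda^2/\pi$ times the area measure. Then $-\log\|\ff(t)\|=\int g(t,s)\,d\mu(s)$, and this is at most $CH$ for $t=0$.

For $|s|\geqslant8$, Harnack's inequality gives $g(t,s)\leqslant3g(0,s)$, so these points contribute at most $CH$. The disc $\{|s|<8\}$ has $\mu$-mass at most $CH$, and $g(t,s)\leqslant\log(32/|t-s|)$. Its points with $|t-s|\geqslant1/R$ thus contribute at most $CH\log(32R)$. The remaining points contribute at most $C\log(32R)$, since $\lambda\leqslant CR$. It remains to use $\log R\leqslant CH$.
\end{proof}

Lemma~\ref{lem:minmod} applies to $f_0$ and to $F_3(\ff)$ with $L=CH$. We claim that it also applies to
\begin{equation}\label{eq:polys}
f_0^\delta\,q(x_1),\qquad\text{with }L=C\delta H^2,
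\end{equation}
whenever $q$ is a polynomial of degree at most $\delta$, with $\delta\geqslant1$, whose largest coefficient has modulus $1$. Indeed, this function is bounded by $\delta+1$. On a disc $\{|t|\leqslant c/R\}$ we have $|f_0|\geqslant c\|\ff\|\geqslant e^{-CH^2}$. The image of that disc under $x_1$ is a fixed neighbourhood of $x_1(0)$, on which $\sup|q|\geqslant e^{-C\delta}$. This proves the claim.

\subsection{Algebraic Branches}
Choose $P\in\mathcal C_D$ for the point $\zeta$ as in Lemma~\ref{lem:approx}. Let $\mathcal T$ be the set of zeros in $\{|t|<8\}$ of $f_0$, of $F_3(\ff)$, and of the functions $q(\zeta,x_1(t))$, where $q\in\mathcal Q_P$ and $q(\zeta,\cdot)\neq0$. By the above,
\begin{equation}\label{eq:count}
\#\mathcal T\leqslant H^C.
\end{equation}

Call a point $s$ \emph{good} if $|s|\leqslant3$ and $\dist(s,\mathcal T)\geqslant10\rho$. Write $U_j(s)=\{|t-s|<j\rho\}$. We call a quantity \emph{moderate} if its modulus is at most $e^{CH^5}$, and \emph{negligible} if its modulus is at most $e^{-cH^6}$, with constants independent of $s$ and $t$. The product of a moderate and a negligible quantity is negligible.

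The numbers $1/r$ and $1/\rho$ are moderate. For good $s$, Lemma~\ref{lem:minmod} shows that $1/f_0$ and $1/F_3(\ff)$ are moderate on $U_9(s)$. Hence so are $x_j$ and $x_j'$.

\begin{lem}\label{lem:branch}
For every good $s$, there is a holomorphic function $\eta$ on $U_9(s)$ such that $P_\zeta(x_1,\eta)=0$, and such that $\eta-x_2$ and $\eta'-x_2'$ are negligible on $U_1(s)$.
\end{lem}

\begin{proof}
Multiply $P_\zeta=\sum_jc_j(x_1)x_2^j$ by a constant so that its largest coefficient has modulus $1$. The holomorphic function $f_0^DP_\zeta(x_1,x_2)$ is bounded by $(D+1)^2$ on $\{|t|<16\}$. By Lemmas~\ref{lem:approx} and~\ref{lem:ode}, it vanishes at $0$ to order at least $D^2/2$. Schwarz's lemma bounds it on $\{|t|\leqslant4\}$ by
\[
(D+1)^2\,4^{-D^2/2}\leqslant e^{-D^2/2}.
\]

The coefficients of $P$ with respect to $x_2$ belong to $\mathcal Q_P$. So we may apply~\eqref{eq:polys} to a $c_j$ having a coefficient of modulus $1$. On $U_9(s)$ this gives $|f_0^Dc_j(x_1)|\geqslant e^{-CDH^5}$. Since $D=H^6$, we obtain
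\begin{equation}\label{eq:ratio}
|P_\zeta(x_1,x_2)|\leqslant e^{-D^2/4}\max_j|c_j(x_1)|\qquad\text{on }U_9(s).
\end{equation}

The set $\mathcal Q_P$ is stable along $t\mapsto(\zeta,x_1(t))$ on $U_9(s)$. Lemma~\ref{lem:roots}(1) gives a factorization
\[
P_\zeta(x_1(t),y)=c(t)\prod_i\bigl(y-\eta_i(t)\bigr)
\]
with at most $D$ factors, repeated according to multiplicity. Each $\eta_i$ is holomorphic, and either omits $0$ and $1$ or is identically equal to one of them. Since $\max_j|c_j(x_1)|\leqslant|c|\prod_i(1+|\eta_i|)$, inequality~\eqref{eq:ratio} yields
\[
\sum_i\log\frac{|x_2-\eta_i|}{1+|\eta_i|}\leqslant-\frac{D^2}4.
\]
In particular the sum is nonempty. For one of the roots, say $\eta$, the corresponding term has mean at most $-D/4$ on the circle $\partial U_4(s)$.

At some point of this circle we thus have $|x_2-\eta|\leqslant(1+|\eta|)/2$, so that $|\eta|\leqslant1+2|x_2|$ is moderate there. By~\eqref{eq:schottky}, $\eta$ is moderate on the whole circle. Hence the subharmonic function $\log|x_2-\eta|$ is at most $CH^5$ on the circle and has mean at most $-D/4+CH^5$. By Poisson's inequality it is at most $-D/12+CH^5$ on $U_2(s)$. Cauchy's estimate gives the bound for the derivative on $U_1(s)$.
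\end{proof}

\subsection{Infinitesimal Deformations}
Put $\Omega=\{|t|\leqslant4\}\setminus\mathcal T$. We call a function on $\Omega$ \emph{almost holomorphic} if, for every good $s$, it differs on $U_1(s)$ from a holomorphic function by a negligible amount. No regularity of the function itself is assumed. A fixed polynomial in almost holomorphic functions, all moderate on these discs, is again almost holomorphic.

Let $e_3=(0,0,0,1)$. For $M\in\operatorname{End}(\C^4)$, put $G_M(X)=-dF_X(MX)\in V$.

\begin{pro}\label{pro:velocity}
There are maps $A_G\colon\Omega\to\C^4$, depending linearly on $G\in V$, such that:
\begin{enumerate}
\item $dF_{\ff}(A_G)+G(\ff)=0$;
\item $\|A_G\|\leqslant Cr^{-1}\|G\|\,\|\ff\|$;
\item for each fixed $G$, the function $m_G=\det[\ff,\ff',A_G,e_3]$ is almost holomorphic;
\item $A_{G_M}=M\ff$ for every $M\in\operatorname{End}(\C^4)$.
\end{enumerate}
\end{pro}

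\begin{proof}
Since $X_F$ is smooth, the $F_j$ form a regular sequence of forms of degree $d-1\geqslant2$. They have no linear syzygy, so $M\mapsto G_M$ is injective. On its image we define $A_G$ by~(4), and then (1)--(3) are clear. By linearity, it suffices to construct $A_G$ for the monomials $G$ in a basis of a complementary subspace.

\smallskip\noindent\textbf{Step 1. Construction.}
As $F\notin\mathcal E_{\partial,H}$, the disc $b(\sigma)=F+r\sigma G$ avoids $\{\Theta_P=0\}$. Lemma~\ref{lem:motion} gives a map $z(\sigma)$ with $z(0)=\zeta$, which we fix. For each $t\in\Omega$, it also gives a holomorphic map
\[
\xi=(\xi_1,\xi_2,\xi_3)\colon\DD\to\C^3,\qquad \xi(0)=x(t),
\]
such that $\mathcal P_P$ is stable along $(b,z,\xi)$. Dots will denote $\sigma$-derivatives at $\sigma=0$. Let $A_G(t)$ be the component of $r^{-1}f_0(t)\,(0,\dot\xi)$ orthogonal to $\ff(t)$.

The universal equation vanishes at $\sigma=0$. By stability, $(F+r\sigma G)(1,\xi(\sigma))\equiv0$. Differentiating, and using $dF_{\ff}(\ff)=0$, we get~(1).

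Put $\xi_0=1$, and choose $j\in\{0,1,2,3\}$ with $|\xi_j(0)|$ maximal. By stability, $\xi_j$ has no zeros, and each ratio $\xi_i/\xi_j$ either omits $0$ and $1$ or is identically equal to one of them. These ratios have modulus at most $1$ at $\sigma=0$. By~\eqref{eq:schottky} and Cauchy's estimate, their derivatives at $0$ are bounded by an absolute constant. So the Fubini--Study speed of $[1:\xi]$ at $\sigma=0$ is bounded. This speed equals $r\|A_G\|/\|\ff\|$, which proves~(2).

\smallskip\noindent\textbf{Step 2. Motion of a branch.}
Fix a good $s$, and take $\eta$ from Lemma~\ref{lem:branch}. Let $q\in\mathcal Q_P$. If $q(\zeta,\cdot)=0$, then $q(z(\sigma),\cdot)=0$ for all $\sigma$, by stability of its coefficients. Otherwise $q(\zeta,x_1(t))\neq0$ for $t\in U_9(s)$.

So, for each $t\in U_9(s)$, the set $\mathcal Q_P$ is stable along $(\sigma,x_1)\mapsto(z(\sigma),x_1)$ on a small bidisc centred at $(0,x_1(t))$. By Lemma~\ref{lem:roots}(1), there is a unique holomorphic germ $Y(\sigma,x_1)$ at this point with
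\[
P\bigl(z(\sigma),x_1,Y(\sigma,x_1)\bigr)=0,\qquad Y(0,x_1(t))=\eta(t).
\]
By uniqueness, $Y(0,x_1(t'))=\eta(t')$ for $t'$ near $t$, and
\[
\beta(t):=\frac{\partial Y}{\partial\sigma}\bigl(0,x_1(t)\bigr)
\]
is a well-defined holomorphic function on $U_9(s)$.

\smallskip\noindent\textbf{Step 3. Comparison.}
Let $t\in U_1(s)$, and let $\xi$ be its trajectory from Step~1. The set $\mathcal Q_P$ is stable along $(z,\xi_1)$ on all of $\DD$. By Lemma~\ref{lem:roots}(1), the germ $Y(\sigma,\xi_1(\sigma))$ extends to a holomorphic root $Y^*$ of $P(z,\xi_1,\cdot)$ on $\DD$. This root either omits $0$ and $1$ or is identically equal to one of them.

Since $P$ is stable along $(z,\xi)$, and distinct roots have disjoint graphs, the function $h=\xi_2-Y^*$ vanishes identically or nowhere. The values $\xi_1(0)$, $\xi_2(0)$ and $Y^*(0)$ are moderate. By~\eqref{eq:schottky}, the functions $\xi_1$ and $h$ are therefore moderate on $\{|\sigma|\leqslant1/2\}$, and so is $\dot\xi_1$. Cauchy's estimate for a holomorphic square root of $h$ gives
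\[
|\dot h|\leqslant4\,|h(0)|^{1/2}\max_{|\sigma|\leqslant1/2}|h|^{1/2}.
\]
As $h(0)=x_2(t)-\eta(t)$ is negligible, so is $\dot h$.

By the chain rule, $x_1'\dot Y^*=x_1'\beta+\eta'\dot\xi_1$. Consequently
\[
m_G=r^{-1}f_0^3\bigl(x_1'\dot\xi_2-x_2'\dot\xi_1\bigr)
=r^{-1}f_0^3x_1'\beta+r^{-1}f_0^3\bigl((\eta'-x_2')\dot\xi_1+x_1'\dot h\bigr).
\]
The first term on the right is holomorphic in $t$, and the second is negligible. This proves~(3).
\end{proof}

\section{\bf Proof of the Main Results}\label{sect:main}

In Subsections~\ref{subsect:diff} and~\ref{subsect:correct} we keep the notation of Section~\ref{sect:discs}, and assume in addition that \emph{$X_F$ contains no line}. Put
\[
\gamma=d(d-5)+1\geqslant1.
\]

\subsection{Constructing a Negatively Twisted Differential}\label{subsect:diff}

\begin{pro}\label{pro:Psi}
There is an almost holomorphic map $\Psi$ from $\Omega$ to a fixed finite-dimensional Hermitian space such that
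\begin{equation}\label{eq:twosided}
c\,\lambda^d\|\ff\|^{-\gamma}\leqslant\|\Psi\|\leqslant Cr^{-d}\lambda^d\|\ff\|^{-\gamma}.
\end{equation}
\end{pro}

\begin{proof}
\textbf{Step 1. Normal components.}
Fix $t\in\Omega$, and suppose that $G(\ff(t))=0$. Then $\ff$, $\ff'$ and $A_G$ all lie in the three-dimensional space $\ker dF_{\ff}$. Hence
\[
\det[\ff,\ff',A_G,\,\cdot\,]=\nu_G\,dF_{\ff},\qquad\text{where }\ \nu_G=\frac{m_G}{F_3(\ff)}.
\]
Since $X_F$ is smooth, $\|dF_{\ff}\|$ is comparable to $\|\ff\|^{d-1}$. Proposition~\ref{pro:velocity}(2) gives
\begin{equation}\label{eq:nu-up}
|\nu_G|\leqslant Cr^{-1}\|G\|\,\lambda\,\|\ff\|^{4-d}.
\end{equation}

For a lower bound, choose a unit vector $w\in\ker dF_{\ff}$ orthogonal to $\ff$ and $\ff'$. Choose $M$ of norm $1$ with $M\ff=\|\ff\|w$ at the point $t$. Then $G_M(\ff(t))=0$ and $\|G_M\|\leqslant C$. By Proposition~\ref{pro:velocity}(4),
\begin{equation}\label{eq:nu-low}
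|\nu_{G_M}|=\frac{\lambda\|\ff\|^3}{\|dF_{\ff}\|}\geqslant c\,\lambda\,\|\ff\|^{4-d}.
\end{equation}

\smallskip\noindent\textbf{Step 2. Moving lines.}
For each monomial $Q$ of degree $d-1$, put
\[
v_Q=\frac1{F_3(\ff)}\bigl(m_{X_0Q},\,m_{X_1Q},\,m_{X_2Q},\,m_{X_3Q}\bigr)\in\C^4.
\]
If a linear form $\ell$ vanishes at $\ff(t)$, then $\ell(v_Q)=\nu_{\ell Q}$. Thus
\[
\|\ff\wedge v_Q\|=\|\ff\|\cdot\max\bigl\{|\nu_{\ell Q}|:\ \ell(\ff(t))=0,\ \|\ell\|=1\bigr\}.
\]

Every form $G$ vanishing at a point $p\in\PP^3$ can be written as $\sum_Q\ell_QQ$, with linear forms $\ell_Q$ vanishing at $p$ and $\|\ell_Q\|\leqslant C\|G\|$. The constant is uniform in $p$, because $(\ell_Q)\mapsto\sum\ell_QQ$ is a surjection of vector bundles on the compact space $\PP^3$. Apply this to $G_M$. Together with~\eqref{eq:nu-up} and~\eqref{eq:nu-low}, it gives
\begin{equation}\label{eq:lines}
c\,\lambda\,\|\ff\|^{5-d}\leqslant\max_Q\|\ff\wedge v_Q\|\leqslant Cr^{-1}\lambda\,\|\ff\|^{5-d}.
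\end{equation}

\smallskip\noindent\textbf{Step 3. Residual intersections.}
For $p,v\in\C^4$, define a form of degree $d-1$ in the covector $\ell$ by
\[
\Pi(p,v)(\ell)=\frac{F\bigl(\ell(p)v-\ell(v)p\bigr)-F\bigl(-\ell(v)p\bigr)}{\ell(p)}.
\]
The numerator is divisible by $\ell(p)$. So the coefficients of $\Pi$ are polynomials in $(p,v)$, homogeneous of degree $d-1$ in $p$ and of degree $d$ in $v$.

Suppose that $p\neq0$ and $F(p)=0$. Then the second term of the numerator vanishes, and $\Pi(p,v)$ is unchanged when a multiple of $p$ is added to $v$. If $p$ and $v$ are orthonormal, then $\Pi(p,v)\neq0$, since otherwise the line through $[p]$ and $[v]$ would lie in $X_F$. By compactness and homogeneity,
\begin{equation}\label{eq:Pi}
c\,\frac{\|p\wedge v\|^d}{\|p\|}\leqslant\|\Pi(p,v)\|\leqslant C\,\frac{\|p\wedge v\|^d}{\|p\|}.
\end{equation}

Put $\Psi=\bigl(\Pi(\ff,v_Q)\bigr)_Q$. Then~\eqref{eq:twosided} follows from~\eqref{eq:lines} and~\eqref{eq:Pi}. Finally, $\Psi$ is a fixed polynomial in $\ff$, in $1/F_3(\ff)$, and in the $m_G$ with $G$ a monomial. On the discs $U_1(s)$ with $s$ good, the first two are holomorphic and moderate. The $m_G$ are almost holomorphic and bounded by $C/r$. Hence $\Psi$ is almost holomorphic.
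\end{proof}

\subsection{Holomorphic Correction}\label{subsect:correct}
By~\eqref{eq:twosided}, \eqref{eq:basic} and Lemma~\ref{lem:lower},
\begin{equation}\label{eq:apriori}
\|\Psi\|\leqslant e^{CH^2}\qquad\text{on }\Omega.
\end{equation}
This bound is much smaller than $1/\rho$, which allows us to correct $\Psi$ across $\mathcal T$.

\begin{lem}\label{lem:correct}
There is a holomorphic map $\widehat\Psi$ on $\{|t|<2\}$ such that $\|\widehat\Psi(t)-\Psi(t)\|\leqslant\rho^{1/3}$ whenever $|t|<2$ and $\dist(t,\mathcal T)\geqslant\sqrt\rho$.
\end{lem}

\begin{proof}
Choose a smooth partition of unity $(\chi_s)$, indexed by $s\in\rho\,\mathbb Z[i]$, with $\chi_s$ supported in $U_1(s)$ and $|\nabla\chi_s|\leqslant C/\rho$. For good $s$, let $\Psi_s$ be holomorphic on $U_1(s)$ with $\Psi_s-\Psi$ negligible. For the other $s$, put $\Psi_s=0$. Set $u=\sum_s\chi_s\Psi_s$.

Let $|t|\leqslant2$. If $\dist(t,\mathcal T)\geqslant11\rho$, then every $s$ with $t\in U_1(s)$ is good. In this case both $u(t)-\Psi(t)$ and
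\[
\bar\partial u(t)=\sum_s\bar\partial\chi_s(t)\,\bigl(\Psi_s(t)-\Psi(t)\bigr)
\]
are negligible. The remaining points form a set of area at most $H^C\rho^2$, by~\eqref{eq:count}. On this set $\|\bar\partial u\|\leqslant e^{CH^2}/\rho$, by~\eqref{eq:apriori}.

The map
\[
\widehat\Psi(t)=u(t)-\frac1\pi\int_{|w|<2}\frac{\bar\partial u(w)}{t-w}\,dA(w)
\]
is holomorphic on $\{|t|<2\}$. If $\dist(t,\mathcal T)\geqslant\sqrt\rho$, the integral is bounded by a negligible quantity plus
\[
C\,H^C\rho^2\cdot\frac{e^{CH^2}}{\rho}\cdot\frac1{\sqrt\rho}.
\]
Since $\rho=e^{-H^3}$, the total error is at most $\rho^{1/3}$ for large $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The set $\mathcal B_d$ is closed, because smoothness and hyperbolicity are open conditions~\cite{Brody}.

Let $\mathcal Z\subset V$ be the set of forms that are singular or vanish on a line. It is a proper algebraic subset, since lines depend on $4$ parameters and each imposes $d+1>4$ conditions. We shall prove that
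\begin{equation}\label{eq:inclusion}
\mathcal B_d\subset\mathcal Z\cup\bigcup_{g\in\mathrm{GL}_4(\mathbb Q)}g\cdot\mathcal E.
\end{equation}
The union is countable, and each $g$ acts linearly on $V$ and preserves $V_{\mathbb R}$. So~\eqref{eq:inclusion} and Lemma~\ref{lem:small} imply the theorem.

Suppose that $F\in\mathcal B_d$ does not lie in the right-hand side of~\eqref{eq:inclusion}. Then $X_F$ is smooth, contains no line, and carries a Brody curve $f$. After a rational change of coordinates, $f$ is adapted, and we still have $F\notin\mathcal E$. All the preceding constructions therefore apply, for arbitrarily large $R$ chosen as in Subsection~\ref{subsect:discs}.

By~\eqref{eq:count}, there are a radius $\tau\in[1,3/2]$ and a point $t_0$ with $|t_0|\leqslant\rho^{1/4}$ such that the circle $\{|t|=\tau\}$ and the point $t_0$ are at distance at least $\sqrt\rho$ from $\mathcal T$. Recall that $\lambda\leqslant CR$ and $\|\ff\|\leqslant1$. Then~\eqref{eq:twosided} and Lemma~\ref{lem:correct} give
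\begin{equation}\label{eq:circle}
\|\widehat\Psi\|\leqslant Cr^{-d}R^d\|\ff\|^{-\gamma}\qquad\text{on }\{|t|=\tau\}.
\end{equation}
By Lemma~\ref{lem:lower} and the maximum principle, $\|\widehat\Psi\|\leqslant e^{CH^2}$ on the unit disc. Cauchy's estimate then shows that
\[
\|\widehat\Psi(t_0)-\widehat\Psi(0)\|\leqslant e^{CH^2}\rho^{1/4}=o(1).
\]

Since $R|t_0|\to0$ and $f'(0)\neq0$, we have $\lambda(t_0)\geqslant cR$. By~\eqref{eq:basic} and Cauchy's estimate, we also have $\|\ff(t_0)\|\leqslant\|\ff(0)\|+C\rho^{1/4}\leqslant2\|\ff(0)\|$. The lower bound in~\eqref{eq:twosided} at $t_0$ is thus at least $cR^d\|\ff(0)\|^{-\gamma}$. This is at least $c$, so it absorbs the errors $o(1)$, and we get
\begin{equation}\label{eq:centre}
\|\widehat\Psi(0)\|\geqslant cR^d\|\ff(0)\|^{-\gamma}.
\end{equation}

Apply the sub-mean value inequality to $\log\|\widehat\Psi\|$ on $\{|t|=\tau\}$, and insert~\eqref{eq:circle} and~\eqref{eq:centre}. The factors $R^d$ cancel, and we obtain
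\[
\gamma\,T(\tau R)
=\gamma\Bigl(\frac1{2\pi}\int_0^{2\pi}\log\|\ff(\tau e^{i\theta})\|\,d\theta-\log\|\ff(0)\|\Bigr)
\leqslant d\sqrt H+C.
\]
But $\gamma\geqslant1$ and $T(\tau R)\geqslant T(R)>H-1$. This is impossible for large $H$, and~\eqref{eq:inclusion} follows. \qed

\subsection{Proof of Corollary~\ref{cor:integer}}
Identify $V_{\mathbb R}$ with $\mathbb R^N$ by means of the coefficients. As $B\to\infty$, the uniform probability measure on $B^{-1}\mathbb Z^N\cap[-1,1]^N$ converges weakly to normalized Lebesgue measure on the cube. The set $\mathcal B_d\cap[-1,1]^N$ is closed and of measure zero, so its mass tends to $0$. Since $\mathcal B_d$ is invariant under scaling, the corollary follows. \qed

\section{\bf Further Perspectives}\label{sect:further}

\subsection{Relaxing ``Almost Every'' to ``General''}
The proof shows that, after a change of coordinates, a smooth nonhyperbolic surface without lines comes very close to infinitely many of the hypersurfaces $\Sigma_{\partial,H}$. It does not place the surface on any one of them. What remains of the Kobayashi conjecture for surfaces is the following question.

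\begin{ques}
For $5\leqslant d\leqslant14$, is $\mathcal B_d$ contained in a proper algebraic subset of $V$?
\end{ques}

\subsection{The Size of the Exceptional Set}
The surfaces containing a line have complex codimension $d-3$. The real Hausdorff codimension of the nonhyperbolic locus among smooth surfaces therefore lies between $2$ and $2(d-3)$. In large dimension, Guo--Hou--Xie~\cite[Theorem~1.1]{GHX} show that lines account for the exact value.

\begin{ques}
Is this codimension equal to $2(d-3)$ for every $d\geqslant5$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L.~V.~Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{Brody} R.~Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

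\bibitem{Clemens} H.~Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 629--636.

\bibitem{Collins} G.~E.~Collins, \emph{Quantifier elimination for real closed fields by cylindrical algebraic decomposition}, Lecture Notes in Comput. Sci. \textbf{33}, Springer, 1975, 134--183.

\bibitem{CR} I.~Coskun and E.~Riedl, \emph{Algebraic hyperbolicity of the very general quintic surface in $\PP^3$}, Adv. Math. \textbf{350} (2019), 1314--1323.

\bibitem{CHLX} T.~Cui, L.~Hou, J.~Liu and S.-Y.~Xie, \emph{A symmetry method for key vanishing lemmas and the $2$-jet Riemann--Roch thresholds}, arXiv:2606.19155.

\bibitem{Dem97} J.-P.~Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 285--360.

\bibitem{Dem11} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011), 1165--1207.

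\bibitem{DEG} J.-P.~Demailly and J.~El Goul, \emph{Hyperbolicity of generic surfaces of high degree in projective $3$-space}, Amer. J. Math. \textbf{122} (2000), 515--546.

\bibitem{Duval} J.~Duval, \emph{Une sextique hyperbolique dans $\PP^3(\C)$}, Math. Ann. \textbf{330} (2004), 473--476.

\bibitem{Ein} L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988), 163--169.

\bibitem{GG} M.~Green and P.~Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, 41--74.

\bibitem{GHX} B.~Guo, L.~Hou and S.-Y.~Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.

\bibitem{HHMX} L.~Hou, D.~T.~Huynh, J.~Merker and S.-Y.~Xie, \emph{Vanishing of invariant $2$-jet differentials and improved hyperbolicity degree bounds in dimension two}, arXiv:2603.14881.

\bibitem{McQ} M.~McQuillan, \emph{Holomorphic curves on hyperplane sections of $3$-folds}, Geom. Funct. Anal. \textbf{9} (1999), 370--392.

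\bibitem{MM} S.~Mori and S.~Mukai, \emph{The uniruledness of the moduli space of curves of genus $11$}, Lecture Notes in Math. \textbf{1016}, Springer, 1983, 334--353.

\bibitem{PP} A.~Parusi\'nski and L.~P\u aunescu, \emph{Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity}, Adv. Math. \textbf{309} (2017), 254--305.

\bibitem{Paun} M.~P\u aun, \emph{Vector fields on the total space of hypersurfaces in the projective space and hyperbolicity}, Math. Ann. \textbf{340} (2008), 875--892.

\bibitem{Pereira} J.~V.~Pereira, \emph{Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier \textbf{51} (2001), 1385--1405.

\bibitem{SY} Y.-T.~Siu and S.-K.~Yeung, \emph{Defects for ample divisors of abelian varieties, Schwarz lemma, and hyperbolic hypersurfaces of low degrees}, Amer. J. Math. \textbf{119} (1997), 1139--1172.

\bibitem{Slod} Z.~S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. \textbf{111} (1991), 347--355.

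\bibitem{Voisin} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.

\bibitem{XZ} S.-Y.~Xie and S.~Zhao, \emph{Kobayashi hyperbolicity of general surfaces via the Poincar\'e problem}, arXiv:2609.06644.

\bibitem{Xu} G.~Xu, \emph{Subvarieties of general hypersurfaces in projective space}, J. Differential Geom. \textbf{39} (1994), 139--172.

\end{thebibliography}

\end{document}
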